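\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{THEOREM}[section]
\newtheorem{lem}[theo]{LEMMA}
\newtheorem{pro}[theo]{PROPOSITION}
\newtheorem{cor}[theo]{COROLLARY}
\theoremstyle{definition}
\newtheorem{defi}[theo]{DEFINITION}
\newtheorem{rem}[theo]{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\uz}{\underline z}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\sc Stable type II blow-up for a nonlinear heat equation with a supercritical damping gradient term}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study nonnegative solutions of the Chipot--Weissler equation $u_t=\Delta u+u^p-|\nabla u|^q$ in the whole range $\frac{2p}{p+1}<q<p$, where the gradient term is supercritical but does not prevent blow-up. In every dimension, an open set of initial data leads to type II blow-up at the rate $(T-t)^{-q/(p-q)}$, and we find the blow-up profile. This set contains all large multiples of any smooth function with nondegenerate maxima. Moreover, every radially nonincreasing blow-up solution is of type II and has an explicit profile. The proof rests on a Li--Yau type inequality and a semiconvexity estimate for $u^{-(p-q)/q}$.
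\end{abstract}

\section{Introduction}

This paper deals with the problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
u_t=\Delta u+u^p+\mu|\nabla u|^q&\mbox{in }\Omega\times(0,T),\\
u=0&\mbox{on }\partial\Omega\times(0,T),\\
u(0)=u_0\in X,
\end{array}\right.
\end{equation}
where $\Omega$ is $\R^N$ or a smooth bounded domain of $\R^N$, $N\ge1$, and
\begin{equation}\label{hyp}
p>1,\qquad \frac{2p}{p+1}<q<p,\qquad \mu<0 .
\end{equation}
Here $X$ is the cone of nonnegative functions in $C^1(\overline\Omega)$ that vanish on $\partial\Omega$, with the $C^1$ norm. If $\Omega=\R^N$, we ask instead that $u_0$ and $\nabla u_0$ tend to $0$ at infinity. We write $T=T(u_0)$ for the maximal existence time and $M(t)=\|u(t)\|_{L^\infty}$. When $T<\infty$, blow-up is of \emph{type I} if $(T-t)^{\frac1{p-1}}M(t)$ is bounded, and of \emph{type II} otherwise.

For $\mu=0$ and Sobolev subcritical $p$, blow-up is of type I (Giga and Kohn \cite{GK}, Quittner \cite{Q}). Bricmont and Kupiainen \cite{BK} and Merle and Zaag \cite{MZ} constructed solutions such that
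\begin{equation}\label{classical}
(T-t)^{\frac1{p-1}}u(x,t)\approx\Big(p-1+\frac{(p-1)^2}{4p}\,\frac{|x|^2}{(T-t)|\log(T-t)|}\Big)^{-\frac1{p-1}} .
\end{equation}
This behavior is stable \cite{MZ}, and it is generic when $N=1$ (Herrero and Vel\'azquez \cite{HV}).

Abdelhedi and Zaag \cite{AZ1} ask how far this picture survives perturbations of the equation. They recover \eqref{classical} under a non-local gradient perturbation (see also \cite{AZ2}). The same holds for \eqref{eq} with $q<\frac{2p}{p+1}$ (Ebde and Zaag \cite{EZ}, Boughrara \cite{B}). In these works the perturbation decays exponentially in similarity variables. For $q=\frac{2p}{p+1}$ the profile changes, but the solutions found by Souplet, Tayachi and Weissler \cite{STW} ($\mu<0$) and by Tayachi and Zaag \cite{TZ} ($\mu>0$) are still of type I. Under \eqref{hyp}, the perturbation grows exponentially in similarity variables.

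Equation \eqref{eq} with $\mu<0$ was introduced by Chipot and Weissler \cite{CW} in 1989. In bounded domains, blow-up occurs for some data exactly when $q<p$ (see \cite{KP,F,SW}, the survey \cite{S} and the book \cite{QS}). Type I estimates are known in several cases when $q<\frac{2p}{p+1}$ \cite{CFQ,FS}. Under \eqref{hyp}, the closest earlier result is due to Chleb\'\i k, Fila and Quittner \cite{CFQ}: radially nonincreasing solutions in a ball blow up only at the origin, and satisfy $u\le C_\beta|x|^{-\beta}$ for all $\beta>\frac q{p-q}$. To our knowledge, neither the blow-up rate nor the exact profile was known for any solution in this range.

We determine both. Since $q\ne\frac{2p}{p+1}$, a parabolic dilation reduces the problem to $\mu=-1$, which we assume from now on. Put
\[
\alpha=\frac q{p-q},\qquad\mbox{so that }\ \alpha>\frac2{p-1}.
\]

\begin{defi}
We write $u_0\in\cG$ if $T<\infty$ and, for some $L>\|u_0\|_{L^\infty}$ and $C>0$,
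\[
|u_t|\le Cu^{p/q}\quad\mbox{wherever }u\ge L .
\]
We write $u_0\in\cR$ if $L$ and $C$ can be chosen so that, in addition, $u_t\ge C^{-1}u^{p/q}$ wherever $u\ge L$.
\end{defi}

\begin{theo}[Existence and stability of type II blow-up]\label{th1}
Assume \eqref{hyp}.
\begin{itemize}
\item[i)] The set $\cR$ is open in $X$, and $T$ is continuous on it. If $u_0\in\cR$, then
\begin{equation}\label{rate}
C^{-1}(T-t)^{-\frac q{p-q}}\le\|u(t)\|_{L^\infty}\le C(T-t)^{-\frac q{p-q}},\qquad 0\le t<T .
\end{equation}
\item[ii)] Let $\varphi\in X$ have bounded continuous derivatives up to order three, and assume that $\Delta\varphi<0$ at every point where $\varphi$ attains its maximum. Then $\lambda\varphi\in\cR$ for all large $\lambda$.
\end{itemize}
\end{theo}

The next result applies to every blow-up solution. We call $x_*$ a blow-up point if $u$ is unbounded near $(x_*,T)$.

\begin{theo}[An alternative, and the profile]\label{th2}
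Assume \eqref{hyp}, $u_0\in X$ and $T<\infty$. Exactly one of the following holds:
\[
\mbox{\rm(a)}\quad\sup_{\{u=L\}}u_t>L^p-1\ \mbox{ for every large }L;\qquad\qquad\mbox{\rm(b)}\quad u_0\in\cG .
\]
In case {\rm(b)}, we have $M(t)\ge C^{-1}(T-t)^{-\alpha}$. Moreover, for each blow-up point $x_*$ there is a compact set $E\subset\mathbb S^{N-1}\times\R$ such that, as $(x,t)\to(x_*,T)$,
\begin{equation}\label{cone}
\alpha\,u(x,t)^{-\frac1\alpha}=\max_{(e,c)\in E}\big(e\cdot(x-x_*)+c(T-t)\big)+o\big(|x-x_*|+T-t\big).
\end{equation}
If $u_0\in\cR$, the maximum is at least $C^{-1}(T-t)$, and locally uniformly in $\xi\in\R^N$,
\begin{equation}\label{profile}
\lim_{t\to T}(T-t)^\alpha u\big(x_*+(T-t)\xi,t\big)=\alpha^\alpha\Big(\max_{(e,c)\in E}(e\cdot\xi+c)\Big)^{-\alpha}.
\end{equation}
\end{theo}

For radially nonincreasing data, case (a) never occurs.

\begin{theo}[Radially nonincreasing solutions]\label{th3}
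Assume \eqref{hyp}, and let $\Omega$ be $\R^N$ or a ball centered at $0$. Let $u_0\in X$ be radially nonincreasing, with $T<\infty$. Then $u_0\in\cG$, so that blow-up is of type II. The origin is the only blow-up point, and
\begin{equation}\label{radprof}
u(x,t)\sim\Big(M(t)^{-\frac1\alpha}+\frac{|x|}\alpha\Big)^{-\alpha}\quad\mbox{as }(x,t)\to(0,T).
\end{equation}
In particular, $u(x,T)\sim(\alpha/|x|)^\alpha$ as $x\to0$. The limit
\[
\lim_{t\to T}(T-t)^\alpha M(t)\in(0,\infty]
\]
exists. If $u_t\ge0$, it is finite and $u_0\in\cR$.
\end{theo}

Rates faster than \eqref{rate} are exceptional, with or without symmetry.

\begin{theo}\label{th4}
Assume \eqref{hyp} and let $\varphi\in X$. For almost every $\lambda>0$ such that $T(\lambda\varphi)<\infty$, the solution with data $\lambda\varphi$ satisfies $M(t)\le C(T-t)^{-\alpha}$. In particular, if $\Omega$ and $\varphi$ are as in Theorem \ref{th3}, the limit in that theorem is finite for almost every such $\lambda$.
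\end{theo}

Although the rate is stable, there is no universal profile when $N\ge2$.

\begin{cor}\label{cor}
Let $N\ge2$, let $\Omega$ be $\R^N$ or a ball centered at $0$, and let $\eps>0$. There is a nonempty open subset of $\cR$ on which, at each blow-up point, \eqref{profile} holds with a set $E$ whose vectors $e$ all lie within $\eps$ of two opposite unit vectors.
\end{cor}

\begin{rem}
Stable type II blow-up thus occurs for every $p>1$, already when $N=1$. Its length scale is $T-t$, much smaller than the parabolic one. When $N=1$, the right-hand side of \eqref{cone} involves both $e=1$ and $e=-1$, because $u\ge0$. Hence $u(x,T)\sim(\alpha/|x-x_*|)^\alpha$ for all $u_0\in\cG$.
\end{rem}

\begin{rem}
Guo and Souplet \cite{GS} showed that a dissipative gradient term can cause type II blow-up. They treated a different, one-dimensional equation, obtained from a dead-core problem by a change of unknown. A related quasi-stationary behavior is known in boundary gradient blow-up for the viscous Hamilton--Jacobi equation (see \cite{PS}).
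\end{rem}

\begin{rem}
We do not prove that $\cR$ is dense among all blow-up data. We also leave open whether case (a), or an infinite limit in Theorem \ref{th3}, actually occurs, and which sets $E$ can be realized.
\end{rem}

We do not linearize around a profile. We work with $z=\alpha u^{-1/\alpha}$, which solves a viscous eikonal equation whose viscosity vanishes with $z$. The main points of the proof are the following.
\begin{itemize}
\item If $u_t\le u^p-1$ on one high level set, then $u_t\le(1-\eps)u^p$ on all higher ones.
\item This bound improves itself to $u_t\le Cu^{p/q}$, that is, to a bound on $-z_t$. The potential of the linearized equation is very large and has no sign. We express it through $\Delta z$ and absorb it in the term $|D^2z|^2$ of Bochner's formula. Such a use of Bochner's formula goes back to Li and Yau \cite{LY}; see Evans \cite{E} for Hamilton--Jacobi equations.
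\item The same barrier, inserted in a tensor maximum principle in the style of Hamilton \cite{H}, gives a semiconvexity estimate for $z$ in space and time. This yields the profile.
\end{itemize}
The radial case also uses an auxiliary function of Friedman--McLeod type \cite{FM}. Theorem \ref{th4} uses the almost everywhere differentiability of monotone functions, as in Struwe's monotonicity trick \cite{St}.

Section 2 sets up the problem. Section 3 proves Theorem \ref{th1} and the technical estimates. Section 4 proves the other statements. The appendix contains the gradient and regularity estimates.

\section{Formulation of the problem}

We use the standard local theory (see \cite{QS}). Problem \eqref{eq} has a unique maximal solution $u\in C([0,T);X)$, which is classical up to the boundary for $t>0$ and obeys the comparison principle. It depends differentiably on $u_0$, and $\|u(t)\|_{C^1}\to\infty$ if $T<\infty$. Since the nonlinearity has H\"older continuous derivatives, $\nabla u$ and $u_t$ are $C^{2,1}$ in $\Omega\times(0,T)$. They solve $\cP\phi=0$, where
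\[
\cP=\partial_t-\Delta+q|\nabla u|^{q-2}\nabla u\cdot\nabla-pu^{p-1}.
\]
For a $C^2$ function $g$, we have
\begin{equation}\label{Pg}
\cP(g(u))=g'(u)\big(u^p+(q-1)|\nabla u|^q\big)-g''(u)|\nabla u|^2-pu^{p-1}g(u).
\end{equation}
We shall often use that $\frac pq=1+\frac1\alpha$ and $\frac{2p}q<p+1$.

Define $K>0$ by $K^q=\frac{q(p+1)}{p(q-1)}$. Let $\Lambda_0=\Lambda_0(N,p,q,\Omega)\ge1$ be a large constant, which will be increased finitely many times. We call $\Lambda\ge\Lambda_0$ \emph{admissible} if $|\nabla u_0|<K(\Lambda+u_0)^{p/q}$ in $\overline\Omega$. Every large $\Lambda$ is admissible, and remains so for nearby data. From now on, $\Lambda$ is admissible. The next three statements are proved in the appendix.

\begin{lem}[Gradient estimate]\label{grad}
We have $|\nabla u|\le K(\Lambda+u)^{p/q}$ in $\overline\Omega\times[0,T)$.
\end{lem}

\begin{lem}[Parabolic regularity near a level set]\label{reg}
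Let $L\ge\Lambda$. There is $r_L>0$, independent of $u$, such that if $u(x_0,t_0)=L$, then $B(x_0,r_L)\subset\Omega$ and
\[
L/2\le u\le2L\quad\mbox{for }\ |x-x_0|\le r_L,\quad|t-t_0|\le r_L,\quad 0\le t<T .
\]
Let $\underline t>0$. On the part $t\ge\underline t$ of the same cylinder with $r_L/2$ in place of $r_L$, the functions $u$, $\nabla u$, $u_t$ are bounded in $C^{2+\vartheta,1+\vartheta/2}$ by a constant $C(L,\underline t)$, for some $\vartheta>0$. If $\|u_0\|_{C^3}\le C_0L$, then $|u_t(x_0,t_0)|\le CL^C$ with $C=C(C_0)$, for all $t_0\ge0$.
\end{lem}

\begin{cor}\label{compact}
Let $T<\infty$ and $L\ge\Lambda$.
\begin{itemize}
\item[i)] $M(t)\to\infty$ as $t\to T$, and the projection of $\{u\ge L\}$ on $\Omega$ is relatively compact in $\Omega$.
\item[ii)] A positive solution of $\cP\phi=0$ in $\Omega\times(0,T)$ has a positive lower bound on $\{u=L,\ t\ge\underline t\}$, for every $\underline t>0$.
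\end{itemize}
\end{cor}

A first consequence of Lemma \ref{grad} is that, on $\{u\ge\Lambda\}$,
\begin{equation}\label{Pup}
\cP(u^p)=pu^{p-2}\big[(q-1)u|\nabla u|^q-(p-1)|\nabla u|^2\big]\ge-\frac p2u^{p-1}.
\end{equation}
Indeed, if $|\nabla u|\le1$, the bracket is at least $-(p-1)\ge-u/2$ for large $\Lambda_0$. If $|\nabla u|\ge1$, it is nonnegative, because $|\nabla u|^{2-q}=o(u)$ as $u\to\infty$.

We now introduce
\[
z=\alpha u^{-\frac1\alpha},\qquad w=|\nabla z|^2,\qquad\zeta=-z_t=u^{-p/q}u_t,\qquad\uz(t)=\alpha M(t)^{-\frac1\alpha},
\]
together with
\[
\gamma=\frac{p(q-1)}{p-q},\qquad m=\alpha+1,\qquad a=u^{p-\frac pq}=\Big(\frac\alpha z\Big)^\gamma,\qquad A=\frac az .
\]
Note that $\zeta/a=u_t/u^p$. The condition $q>\frac{2p}{p+1}$ means exactly that $\gamma>1$. Equation \eqref{eq} becomes
\begin{equation}\label{eqz}
z_t=\Delta z+G(z,\nabla z),\qquad G(z,P)=-\frac{m|P|^2}z-a(z)\big(1-|P|^q\big).
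\end{equation}
On $\{u\ge\Lambda\}$ we have $z\le1$ if $\Lambda_0$ is large, and Lemma \ref{grad} gives
\begin{equation}\label{w1}
w+1\le w_1:=4^{p/q}K^2+1 .
\end{equation}
The derivatives of $z$ solve $\cL\phi=V\phi$, where
\[
\cL=\partial_t-\Delta-b\cdot\nabla,\qquad b=\Big(qa|\nabla z|^{q-2}-\frac{2m}z\Big)\nabla z,
\]
\begin{equation}\label{V}
V=\frac{mw}{z^2}+\gamma A\big(1-w^{q/2}\big)=\frac\gamma z(\Delta z+\zeta)-(\gamma-1)\frac{mw}{z^2}.
\end{equation}
The second expression of $V$ follows from \eqref{eqz}. We also have
\begin{equation}\label{Lz}
\cL z=\frac{mw}z-a\big(1+(q-1)w^{q/2}\big).
\end{equation}

For $L\ge\Lambda$ and $0\le t_0<t_1\le T$, we put
\[
\cD=\cD_L(t_0,t_1)=\{u>L,\ t_0<t<t_1\},
\]
\[
\partial_p\cD=\{u\ge L,\ t=t_0\}\cup\{u=L,\ t_0\le t<t_1\}.
\]
We take $t_0=0$ only when $L>\|u_0\|_{L^\infty}$ or $u_0\in C^3$. For $t'<t_1$, the part $t\le t'$ of $\overline\cD$ is compact and all coefficients are bounded on it, so the maximum principle applies. We write $\ell=\alpha L^{-1/\alpha}$, so that $\{u\ge L\}=\{z\le\ell\}$.

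\section{Existence and stability}

We first state the technical results and deduce Theorem \ref{th1}. Their proofs follow in Section \ref{tech}.

\subsection{Proof of the existence and of the stability}

\subsubsection{The main estimates}

\begin{pro}[Comparison]\label{comp}
Let $\cD=\cD_L(t_0,t_1)$ and $c>0$.
\begin{itemize}
\item[i)] If $\zeta\ge c$ on $\partial_p\cD$, then $\zeta\ge e^{-2}c$ in $\cD$. If $\zeta\ge-c$ on $\partial_p\cD$, then $\zeta\ge-e^2c$ in $\cD$.
\item[ii)] Let $\cL\phi=V\phi$. If $\zeta\ge-1/z$ in $\cD$ and $\phi\ge c$ on $\partial_p\cD$, then $\phi\ge e^{-2}c$ in $\cD$. If $\zeta\le1/z$ in $\cD$, then $\sup_\cD|\phi|\le e^2\sup_{\partial_p\cD}|\phi|$.
\end{itemize}
\end{pro}

\begin{pro}[One-level criterion]\label{key}
If $u_t\le u^p-1$ on $\partial_p\cD_L(t_0,t_1)$, then $\zeta\le C$ in $\cD_L(t_0,t_1)$. The constant depends only on $N,p,q$ and on an upper bound for $\max(L,M(t_0))$.
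\end{pro}

\begin{pro}[Semiconvexity]\label{semi}
If $u_0\in\cG$, there are $\sigma\in(0,1)$, $\ell>0$ and $C>0$ such that $D^2_{x,t}z\ge-Cz^{-\sigma}I$ on $\{z\le\ell\}$.
\end{pro}

\begin{pro}[Radial solutions]\label{rad}
Under the assumptions of Theorem \ref{th3}, there are $k<\gamma$, $\ell>0$ and $C>0$ such that $\zeta\le Cz^{-k}$ on $\{z\le\ell\}$.
\end{pro}

The first two propositions give a way to enter $\cR$.

\begin{lem}\label{entry}
Let $L\ge\Lambda$, $c>0$ and $t_0\le t'<\min(T,t_1)$, with $t_1<\infty$. Assume that
\[
cu^{p/q}\le u_t\le u^p-1\quad\mbox{on }\partial_p\cD_L\big(t_0,\min(T,t_1)\big),
\]
that $M(t')>L$, and that $\uz(t')<e^{-2}c\,(t_1-t')$. Then $T<t_1$ and $u_0\in\cR$.
\end{lem}

\begin{proof}
By Proposition \ref{comp}, $z_t\le-e^{-2}c$ in $\cD$. At a minimum point of $z(\cdot,t')$, the function $z$ would therefore vanish before $t_1$, so $T<t_1$. Proposition \ref{key} bounds $\zeta$ from above in $\cD$. It remains to raise $L$ above $\sup_{t\le t_0}M(t)$.
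\end{proof}

\subsubsection{Proof of Theorem \ref{th1} i)}

If $u_0\in\cR$, then $C^{-1}\le-z_t\le C$ where $z$ is small, and $\uz(t)\to0$. Hence $\uz(t)$ is comparable to $T-t$, which is \eqref{rate}.

Let $\hat u_0\in\cR$, and mark with a hat the corresponding quantities. Fix $\Lambda$ admissible for all data near $\hat u_0$. Choose $c,C_1>0$ and $L\ge\Lambda$ such that
\[
2c\le\hat\zeta\le C_1\ \mbox{ on }\{\hat u\ge L/4\},\qquad(C_1+c)s^{p/q}\le s^p-1\ \mbox{ for }s\ge L .
\]
By Lemma \ref{reg}, every small $\delta>0$ has the following property, for all data near $\hat u_0$. If $u(x,t)=L$ and $\hat T/2\le t_0\le t\le t_0+\delta$, then
\[
u(x,t_0)\ge L/2\quad\mbox{and}\quad|\zeta(x,t)-\zeta(x,t_0)|\le c/2 .
\]
Fix such a $\delta$. Choose $t_0\in(\hat T/2,\hat T)$ with $\hat T-t_0<\delta$, $\hat M(t_0)>L$ and $\hat\uz(t_0)<e^{-2}c\delta$. If $u_0$ is close enough to $\hat u_0$, then $T>t_0$ and the last two inequalities hold for $u$. Moreover, at time $t_0$, we have $\hat u\ge L/4$ and $|\zeta-\hat\zeta|\le c/2$ wherever $u\ge L/2$. Therefore
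\[
c\le\zeta\le C_1+c\quad\mbox{on }\partial_p\cD_L\big(t_0,\min(T,t_0+\delta)\big).
\]
Lemma \ref{entry} gives $u_0\in\cR$ and $|T-\hat T|<\delta$. Note also that the bound of Proposition \ref{key} is uniform for $u_0$ near $\hat u_0$. \qed

\subsubsection{Proof of Theorem \ref{th1} ii)}

We may assume that $\max\varphi=1$. Fix $\delta\in(0,\frac18)$ such that $\Delta\varphi<0$ on the compact set $\{\varphi\ge1-4\delta\}$. Below, $\lambda\to\infty$ and constants do not depend on $\lambda$. The number $\Lambda=\delta\lambda/2$ is admissible for $u_0=\lambda\varphi$. Put
\[
t_*=\frac{\lambda^{1-p}}{p-1},\qquad t_1=(1-\delta)^{1-p}\,t_* .
\]
Comparison with the ODE gives $T\ge t_*$. We only consider times $t<\min(T,t_1)$.

\medskip\noindent\textbf{Step 1: Rough bounds.}
The function $\lambda\varphi-C\lambda^qt$ is a subsolution of $u_t=\Delta u-|\nabla u|^q$, and $\lambda^qt_1=o(\lambda)$. Hence
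\begin{equation}\label{low}
u>\lambda/2\quad\mbox{where }\varphi\ge1-4\delta .
\end{equation}
Next, let $y=(\Lambda+u)^{1-p}$. By Lemma \ref{grad}, $|\nabla u|^2=o((\Lambda+u)^{p+1})$ uniformly, so $y_t-\Delta y\ge-(p-1)-o(1)$. Since $\Delta y(0)=o(1)$, the maximum principle gives $y\ge y(0)-(p-1+o(1))t$. Where $\varphi\le1-2\delta$, this yields
\[
\lambda^{p-1}y\ge(1-\tfrac32\delta)^{1-p}-(1-\delta)^{1-p}-o(1).
\]
Thus there is $H>1$ such that
\begin{equation}\label{up}
u<H\lambda\quad\mbox{where }\varphi\le1-2\delta .
\end{equation}
Finally, we claim that for each $H'>1$ and all large $\lambda$,
\begin{equation}\label{high}
M(t')\ge H'\lambda\quad\mbox{for some }t'<t_* .
\end{equation}
Indeed, $v=u/\lambda$, as a function of $\tau=\lambda^{p-1}t$, solves
\[
v_\tau=\lambda^{1-p}\Delta v+v^p-\lambda^{q-p}|\nabla v|^q .
\]
Let $\bar v$ solve $\bar v_\tau=\bar v^p$ with $\bar v(0)=\varphi$, and let $\tau'<\frac1{p-1}$ satisfy $\max\bar v(\tau')=H'+1$. Put $C_1=1+p(H'+1)^{p-1}$ and $\underline v=\bar v-e^{C_1(\tau-\tau')}$. On $\{\underline v>0,\ \tau\le\tau'\}$, the function $\bar v$ is bounded in $C^2$, and $\underline v_\tau-\underline v^p\le-e^{-C_1\tau'}$. So $\underline v$ is a subsolution there for large $\lambda$, and \eqref{high} follows.

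\medskip\noindent\textbf{Step 2: Estimates of $u_t$ on the level $H\lambda$.}
Let
\[
\Psi=u^ke^\rho,\qquad\rho=\lambda^{1/\alpha}(1-3\delta-\varphi).
\]
On $\{u\ge\lambda/2\}$, the quantities $|\nabla\rho|$, $|\Delta\rho|$ and $|\nabla u|/u$ are at most $Cu^{1/\alpha}$, and $|\nabla u|^{q-1}|\nabla\rho|\le Cu^{p-1}$. By \eqref{Pg},
\[
\cP\Psi\ge\big((k-p-C)u^{p-1}-Ck^2u^{2/\alpha}\big)\Psi .
\]
As $2/\alpha<p-1$, we can fix $k$ so that $\cP\Psi\ge0$ there for large $\lambda$. By \eqref{Pup}, the functions
\[
\phi_1=u_t-u^p+2,\qquad\phi_2=(\lambda/4)^p-u_t
\]
satisfy $\cP\phi_i\le0$ on the same set. At $t=0$ we have $u_t-u^p=\lambda\Delta\varphi-\lambda^q|\nabla\varphi|^q$, so $\phi_i(0)\le0$ on $\{\varphi\ge1-4\delta\}$. By \eqref{low}, the rest of $\partial_p\cD_{\lambda/2}(0,\min(T,t_1))$ lies in $\{\varphi<1-4\delta\}$. There $\Psi\ge\exp(\delta\lambda^{1/\alpha})$, while $\phi_i\le C\lambda^C$ by Lemma \ref{reg}. Hence $\phi_i\le\Psi$ on $\{u\ge\lambda/2\}$.

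By \eqref{up}, on $\{u=H\lambda\}$ we have $\Psi\le(H\lambda)^k\exp(-\delta\lambda^{1/\alpha})\le1$. Thus, for some $c_1>0$,
\[
c_1\lambda^{p-\frac pq}u^{\frac pq}\le u_t\le u^p-1\quad\mbox{on }\{u=H\lambda\}.
\]

\medskip\noindent\textbf{Step 3: Conclusion.}
We apply Lemma \ref{entry} with $L=H\lambda$, $t_0=0$, $c=c_1\lambda^{p-p/q}$ and $t'$ given by \eqref{high}. We have $\uz(t')\le\alpha(H'\lambda)^{-1/\alpha}$, and $c(t_1-t')\ge c_2\lambda^{-1/\alpha}$ with $c_2>0$ independent of $H'$. The assumptions of the lemma hold if $H'$ is large enough. \qed

\subsection{Proof of the technical results}\label{tech}

\subsubsection{A barrier for the linearized equation}

Let $W=w$ and $\cH=|D_x^2z|^2$. If $|\zeta|\le\kappa$ for some constant $\kappa$, we also allow
\[
W=w+\kappa^{-2}\zeta^2,\qquad\cH=|D_x^2z|^2+\kappa^{-2}|\nabla\zeta|^2 .
\]
In both cases, on $\{u\ge\Lambda\}$,
\begin{equation}\label{boch}
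\cL W=2VW-2\cH,\qquad W\le w_1,\qquad|\nabla W|^2\le4W\cH,\qquad|\Delta z|^2\le N\cH .
\end{equation}

\begin{lem}\label{barrier}
Let $0<\eta\le\frac1{8w_1}$. Let $h$ be a $C^2$ function with $0\le zh'(z)\le C_1$ and $z^2|h''(z)|\le C_1$, and put $\Psi=\exp(-\eta W-h(z))$. Then, on $\{u\ge\Lambda\}$,
\begin{align}
\frac{\cL\Psi}\Psi-V&\ge\frac\eta2\cH+ah'-(1+2\eta w_1)\frac{\gamma\zeta^+}z-\frac C{\eta z^2},\label{super}\\
\frac{\cL(\Psi^{-1})}{\Psi^{-1}}-V&\le-ah'+\frac{\gamma\zeta^-}z+\frac C{\eta z^2},\label{sub}
\end{align}
where $\zeta^\pm=\max(\pm\zeta,0)$ and $C=C(N,p,q,C_1)$.
\end{lem}

\begin{proof}
We use $\cL e^f=e^f(\cL f-|\nabla f|^2)$. By \eqref{boch} and \eqref{Lz},
\[
\cL\log\Psi=-2\eta VW+2\eta\cH-h'\cL z+h''w\ge-2\eta VW+2\eta\cH+ah'-Cz^{-2},
\]
\[
|\nabla\log\Psi|^2\le8\eta^2w_1\cH+2h'^2w\le\eta\cH+Cz^{-2}.
\]
The second expression in \eqref{V} gives
\[
(1+2\eta W)V\le(1+2\eta w_1)\frac\gamma z\big(|\Delta z|+\zeta^+\big),
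\]
\[
-(1-2\eta W)V\le\frac\gamma z\big(|\Delta z|+\zeta^-\big)+\frac C{z^2}.
\]
Since $2\gamma|\Delta z|/z\le\frac\eta2\cH+\frac C{\eta z^2}$, both inequalities follow.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{comp}}]
Take $W=w$, $\eta=\frac1{8w_1}$ and $h=(z/\ell)^{\gamma-1}$. Then $e^{-2}\le\Psi\le1$ in $\cD$, and
\[
ah'=(\gamma-1)\alpha^\gamma\ell^{1-\gamma}z^{-2}.
\]
Since $\gamma>1$, the factor $\ell^{1-\gamma}$ is large if $\Lambda_0$ is. Lemma \ref{barrier} then gives $\cL\Psi>V\Psi$ wherever $\zeta\le1/z$, and $\cL(\Psi^{-1})<V\Psi^{-1}$ wherever $\zeta\ge-1/z$. This proves ii).

For i), compare $\zeta$ with $c'\Psi^{-1}$ for $0<c'<e^{-2}c$, and compare $-\zeta$ with $c''\Psi$ for $c''>e^2c$. At a first contact point, $\zeta>0$ in the first case and $\zeta<0$ in the second. So the relevant strict inequality holds there, and contact is impossible.
\end{proof}

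\subsubsection{The one-level criterion}

\begin{proof}[\textbf{Proof of Proposition \ref{key}}]
Let $L_1\ge\max(L,M(t_0))$ and $\eps=\frac12L_1^{-p}$.

\medskip\noindent\textbf{Step 1.}
The function $\phi=u_t-(1-\eps)u^p+\frac12$ is nonpositive on $\partial_p\cD$. By \eqref{Pup},
\[
\cP\phi=-(1-\eps)\cP(u^p)-\frac p2u^{p-1}\le0 .
\]
Hence $\phi\le0$, so that
\begin{equation}\label{theta}
\zeta\le(1-\eps)a\quad\mbox{in }\cD .
\end{equation}

\noindent\textbf{Step 2.}
Fix $\eta\le\frac1{8w_1}$ so small that
\[
\frac{(1-\frac\eps2)e^{-\eta w_1}}{1+\eta}>1-\eps,\qquad(1+2\eta w_1)\Big(1-\frac\eps2\Big)\le1 .
\]
For $\ell_1<\alpha L_1^{-1/\alpha}$, consider in $\cD\cap\{z\le\ell_1\}$ the function
\[
\Psi=Z(z)\exp\Big(-\eta w-\eta\Big(\frac z{\ell_1}\Big)^{\gamma-1}\Big),\qquad Z(z)=\frac{(1-\frac\eps2)\alpha^\gamma}{z^\gamma+\eta\ell_1^\gamma}.
\]
It is of the form considered in Lemma \ref{barrier}, with $C_1=C_1(\gamma)$ and
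\[
ah'=\frac{\eta(\gamma-1)\alpha^\gamma\ell_1^{1-\gamma}}{z^2}+\frac{\gamma Z}{(1-\frac\eps2)z}.
\]
This region does not meet $\{t=t_0\}$. On $\{z=\ell_1\}$, we have $\zeta<\Psi$ by \eqref{theta}. At a first point where $\zeta=\Psi$, we would have $\cL\Psi\le V\Psi$ and $0<\zeta\le Z$. But \eqref{super} would then give
\[
\frac{\cL\Psi}\Psi-V\ge\Big(\eta(\gamma-1)\alpha^\gamma\ell_1^{1-\gamma}-\frac C\eta\Big)\frac1{z^2}>0
\]
for small $\ell_1$. Hence $\zeta\le Z\le a(\ell_1)/\eta$ where $z\le\ell_1$. In the rest of $\cD$, \eqref{theta} gives $\zeta\le a(\ell_1)$.
\end{proof}

\subsubsection{Semiconvexity}

\begin{proof}[\textbf{Proof of Proposition \ref{semi}}]
Let $|\zeta|\le C_0$ where $z$ is small. We work in $\{z\le\ell\}$, with $\ell\le1/C_0$ so small that this set does not meet $\{t=0\}$. Let $\kappa\ge C_0$ be a constant to be fixed, and put $D=(\nabla,\kappa^{-1}\partial_t)$ and $W=|Dz|^2$.

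\medskip\noindent\textbf{Step 1: An inequality for second derivatives.}
For a unit vector $\nu=(\nu',\nu_0)\in\R^N\times\R$, let $\phi=\nu\cdot Dz$ and $\psi=\nu\cdot D^2z\,\nu$. We claim that, in the viscosity sense,
\begin{equation}\label{psi}
\cL\psi\ge V\psi+R,\qquad R=G_{zz}\phi^2+2\phi\,G_{zP}\cdot\nabla\phi-\frac{2m}z|\nabla\phi|^2 .
\end{equation}
Formally, we differentiate \eqref{eqz} twice and drop the nonnegative term that comes from the Hessian of $F(P)=|P|^q$. To justify this, let the superscripts $\pm$ denote translation by $\pm\eps(\nu',\kappa^{-1}\nu_0)$, and let $\delta^2f=f^++f^--2f$. The functions $\psi_\eps=\eps^{-2}\delta^2z$ are $C^{2,1}$ and converge locally uniformly to $\psi$. The only nonsmooth part of $G$ is $aF$, and
\[
\delta^2(aF)=a\,\delta^2F+F\,\delta^2a+\sum_\pm(a^\pm-a)(F^\pm-F).
\]
By convexity, $\delta^2F\ge F_P(\nabla z)\cdot\nabla\delta^2z$. Moreover, $F(\nabla z)$ is $C^1$ in $(x,t)$. Taylor's formula for the other terms gives $\cL\psi_\eps\ge V\psi+R-o(1)$ locally uniformly. The stability of viscosity supersolutions yields \eqref{psi}.

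\medskip\noindent\textbf{Step 2: The tensor maximum principle.}
Since $\gamma>1$, we can fix $\sigma\in(0,1)$ with $2\sigma-4>-\gamma-1$. Let $\eta=\frac1{8w_1}$ and
\[
\Theta=Bz^{-\sigma}e^{-\eta W},\qquad B\ge1 .
\]
By \eqref{super}, and since $\zeta\le1/z$,
\begin{equation}\label{Th}
\cL\Theta-V\Theta\ge\Theta\Big(\frac\eta2\cH+\sigma A-Cz^{-2}\Big).
\end{equation}
Suppose that the matrix $D^2z+\Theta I$ is positive definite on $\{z=\ell\}$, but first acquires a unit null vector $\nu$ at an interior point. At that point, $\psi=-\Theta$ and $\nabla\phi=-\Theta\nu'$, and \eqref{psi} gives
\begin{equation}\label{contact}
\cL\Theta-V\Theta+R\le0 .
\end{equation}
We estimate the three terms of $R$, with constants independent of $B$.

First, by \eqref{eqz},
\[
|G_{zz}|=\Big|\frac{2mw}{z^3}+\gamma(\gamma+1)\frac{a(1-w^{q/2})}{z^2}\Big|\le C\big(z^{-3}+z^{-2}|\Delta z|\big).
\]
Since $\phi^2\le w_1$ and $\Theta\ge e^{-1}z^{-\sigma}$, we get
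\[
|G_{zz}\phi^2|\le\frac\eta4\Theta\cH+\frac C{\Theta z^4}+\frac C{z^3}\le\frac\eta4\Theta\cH+C\Theta z^{2\sigma-4}.
\]
Second, $G_{zP}=2mz^{-2}\nabla z-\gamma qA|\nabla z|^{q-2}\nabla z$. Since $\phi=\nu'\cdot\nabla z-\nu_0\zeta/\kappa$, we have $\phi\,(\nu'\cdot\nabla z)\ge-|\nabla z|C_0/\kappa$. Therefore
\[
2\phi\,G_{zP}\cdot\nabla\phi\ge-\Theta\Big(2\gamma q\,w_1^{\frac{q-1}2}\frac{C_0}\kappa A+Cz^{-2}\Big)\ge-\Theta\Big(\frac\sigma2A+Cz^{-2}\Big),
\]
once $\kappa$ is fixed large enough. Third, $|\nabla\phi|\le\min(\Theta,\sqrt\cH)$, so
\[
\frac{2m}z|\nabla\phi|^2\le\frac\eta4\Theta\cH+C\Theta z^{-2}.
\]
Together with \eqref{Th} and \eqref{contact}, these bounds give $\frac\sigma2\alpha^\gamma z^{-\gamma-1}\le Cz^{2\sigma-4}$. This is false for $z\le\ell$ if $\ell$ is small, independently of $B$.

Fix such an $\ell$. By Lemma \ref{reg}, $D^2z$ is bounded on $\{z=\ell\}$. We can therefore choose $B$ so that $D^2z+\Theta I>0$ there, and hence on all of $\{z\le\ell\}$.
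\end{proof}

\subsubsection{Radially nonincreasing solutions}

\begin{proof}[\textbf{Proof of Proposition \ref{rad}}]
Let $r=|x|$, $P=z_r$ and $n=\gamma+1>2$, so that $A=\alpha^\gamma z^{-n}$. The function $-\partial_1u$ solves $\cP\phi=0$, is nonnegative for $x_1>0$ and vanishes for $x_1=0$. By the strong maximum principle and Hopf's lemma, for $t>0$ we have $P>0$ when $r>0$, and $z_{rr}(0,t)>0$. Moreover,
\[
\cL P=\Big(V-\frac{N-1}{r^2}\Big)P,\qquad b=\beta\frac xr\quad\mbox{with }\beta\ge-\frac{2mP}z .
\]

\noindent\textbf{Step 1: A lower bound on the slope.}
We claim that there are $\delta,\ell,B>0$ and $t_0<T$ such that
\begin{equation}\label{slope}
P\ge\Gamma:=\frac{\delta r}{\sqrt S},\qquad S=Bz^n+r^2,\qquad\mbox{on }\{z\le\ell,\ t\ge t_0\}.
\end{equation}
Let $\cL'=\cL-\frac2r\partial_r$. As $S^{-1/2}$ is a convex function of $S$,
\[
\frac{\cL\Gamma}\Gamma+\frac{N-1}{r^2}\le-\frac\beta r-\frac{\cL'S}{2S}.
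\]
A direct computation gives
\[
\frac\beta r+\frac{\cL'S}{2S}=\frac{Bz^n}S\Big[\frac\beta r+\frac n2\Big(\frac{\cL z}z-\frac{2P}{rz}-(n-1)\frac{P^2}{z^2}\Big)\Big]-\frac{N+2}S .
\]
Let $\delta\le1\le B$. At points where $P\le\Gamma$, we have $P\le\delta$ and $P/r\le z^{-n/2}$. At such points, by \eqref{V} and \eqref{Lz},
\[
V+\frac\beta r+\frac{\cL'S}{2S}\ge A\Big[\gamma(1-\delta^q)-\frac n2\big(1+(q-1)\delta^q\big)\Big]-Cz^{-\frac n2-1}-\frac{N+2}{Bz^n}.
\]
Since $\gamma>n/2$ and $n>2$, we can fix $\delta$ and $\ell$ so that the right-hand side is positive for $z\le\ell$ and all large $B$. Thus $\big(\cL-V+\frac{N-1}{r^2}\big)(P-\Gamma)\ge0$ wherever $P<\Gamma$.

Choose $t_0>0$ such that $\uz(t)\le\ell/2$ for $t\ge t_0$. By \eqref{w1}, $r$ is bounded away from $0$ on $\{z=\ell,\ t\ge t_0\}$. The proof of Corollary \ref{compact} ii), applied to $-\partial_1u$, shows that $P$ has a positive lower bound there. At $t=t_0$, we have $P\ge cr$ for some $c>0$. So $P\ge\Gamma$ on the parabolic boundary if $B$ is large, and $P=\Gamma$ at $r=0$. The maximum principle gives \eqref{slope}.

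\medskip\noindent\textbf{Step 2: A supersolution.}
Let $Y=r^2z^{-n}$ and $f=1/(1+Y)$. Using $r/z\le Y^{1/2}$, \eqref{w1} and \eqref{Lz}, we find
\[
|\nabla Y|\le Cz^{-n/2}(Y^{1/2}+Y),\qquad\cL Y\le z^{-n}\big(-2N+CY^{1/2}+CY\big).
\]
Consequently,
\[
|\nabla f|^2\le Cz^{-n},\qquad\cL f\ge z^{-n}\,\frac{2N-C(Y^{1/2}+Y)}{(1+Y)^2}.
\]
So $\cL f\ge-Cz^{-n}$ everywhere, and $\cL f\ge z^{-n}$ when $Y\le Y_0$, for some $Y_0>0$. When $Y\ge Y_0$, \eqref{slope} bounds $P$ from below by a positive constant.

For $0<k<\gamma$, the function $\Psi=z^{-k}e^{\eta f}$ satisfies
\[
\frac{\cL\Psi}\Psi-V\ge\big[\gamma AP^q+\eta\cL f-C\eta^2z^{-n}\big]-(\gamma-k)A-Cz^{-2}.
\]
For small $\eta>0$, the bracket is at least $c(\eta)A$ in both regions, with $c(\eta)>0$. Take $k$ with $\gamma-k\le c(\eta)/2$. Then reduce $\ell$ so that $\cL\Psi\ge V\Psi$ on $\{z\le\ell\}$ and this set lies in $\{t>t_0\}$. Since $\zeta$ is bounded on $\{z=\ell\}$, the maximum principle gives $\zeta\le C\Psi\le Cz^{-k}$.
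\end{proof}

\section{Proof of Theorems \ref{th2}, \ref{th3}, \ref{th4} and Corollary \ref{cor}}

Let $T<\infty$ and $L>\max(\Lambda,\|u_0\|_{L^\infty})$. By Lemma \ref{reg} and Proposition \ref{comp} i),
\begin{equation}\label{zlow}
\zeta\ge-C\quad\mbox{on }\{u\ge L\},
\end{equation}
and the constant is uniform for nearby data. If $u_0\in\cG$ and $\ell$ is small, then $\min(z,\ell)$ is Lipschitz continuous in $(x,t)$. It therefore extends to $t=T$, and its zeros at $t=T$ are the blow-up points. We first describe the limits of rescalings of $z$.

\begin{lem}\label{eik}
Let $u_0\in\cG$, $t_j<T$, $\rho_j\to0^+$ and $z(x_j,t_j)=O(\rho_j)$. A subsequence of $z_j(\xi)=z(x_j+\rho_j\xi,t_j)/\rho_j$ converges locally uniformly in $\R^N$. Its limit $Z$ is convex and satisfies $|\nabla Z|=1$ almost everywhere.
\end{lem}

\begin{proof}
Compactness follows from \eqref{w1}. By Proposition \ref{semi}, $D^2z_j\ge-C\rho_j^{1-\sigma}z_j^{-\sigma}I$, so $Z$ is locally convex where it is positive. A nonnegative continuous function with this property is convex, as one sees by restricting it to lines.

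Since $\zeta$ is bounded, equation \eqref{eqz} gives, locally uniformly,
\[
1-|\nabla z_j|^q=\rho_j^{\gamma-1}(z_j/\alpha)^\gamma\Delta z_j+o(1).
\]
By Alexandrov's theorem, $Z$ is twice differentiable at almost every $\xi$. At such a point we can touch $Z$ strictly from above by a paraboloid. This yields $\xi_j\to\xi$ with $\nabla z_j(\xi_j)\to\nabla Z(\xi)$ and $\Delta z_j(\xi_j)\le C$. Since $\gamma>1$, we get $|\nabla Z(\xi)|\ge1$. Touching from below gives the opposite inequality.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Since $p/q<p$, (b) excludes (a). If (a) fails, then $u_t\le u^p-1$ on $\{u=L\}$ for some $L>\max(\Lambda,\|u_0\|_{L^\infty})$. Proposition \ref{key} and \eqref{zlow} then give (b).

Assume (b). The function $\uz$ is Lipschitz near $T$ and tends to $0$. So $\uz(t)\le C(T-t)$, which is the lower bound on $M(t)$.

Let $x_*$ be a blow-up point. Fix $(\xi,\tau)$ with $\tau>0$, and put $f(\rho)=z(x_*+\rho\xi,T-\rho\tau)$. For small $\rho>0$, the function $f$ is positive, Lipschitz and $C^2$, with $f(0^+)=0$ and $f''\ge-Cf^{-\sigma}$. We claim that $f(\rho)/\rho$ has a limit as $\rho\to0$.

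Let $d=\limsup_{\rho\to0}f'(\rho)$. If $d\le0$, the limit is $0$. Suppose that $d>0$. Since $\sigma<1$, there is $C'$ such that $f'^2+C'f^{1-\sigma}$ is nondecreasing on any interval where $f'>0$. Choose $\rho_1$ such that $C'f^{1-\sigma}<d^2/2$ on $(0,\rho_1)$. Starting from points $\rho_j\to0$ with $f'(\rho_j)\to d$, we obtain
\[
f'>0\quad\mbox{and}\quad f'^2\ge d^2-C'f^{1-\sigma}\quad\mbox{on }(0,\rho_1).
\]
Hence $f'\to d$, which proves the claim.

The functions $z(x_*+\rho\xi,T-\rho\tau)/\rho$ are uniformly Lipschitz on bounded sets. They therefore converge, locally uniformly in $\R^N\times[0,\infty)$, to a function $Z(\xi,\tau)$ that is homogeneous of degree one. As in Lemma \ref{eik}, Proposition \ref{semi} shows that $Z$ is convex. The same lemma gives $|\nabla_\xi Z|=1$ almost everywhere.

Let $E$ be the closure of the set of gradients $(\nabla_\xi Z,\partial_\tau Z)$, taken at the points with $\tau>0$ where $Z$ is differentiable and $|\nabla_\xi Z|=1$. By convexity and homogeneity,
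\[
Z(\xi,\tau)=\max_{(e,c)\in E}(e\cdot\xi+c\tau).
\]
This is \eqref{cone}. If $u_0\in\cR$, then $\partial_\tau Z\ge C^{-1}$. So $Z\ge C^{-1}\tau$, and \eqref{profile} follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
By Proposition \ref{rad}, $u_t/u^p=\zeta/a\le Cz^{\gamma-k}$ where $z$ is small. So (a) fails, and $u_0\in\cG$.

Let $(x_j,t_j)\to(0,T)$ and $\rho_j=\uz(t_j)+|x_j|$. Apply Lemma \ref{eik} to $z(\rho_j\xi,t_j)/\rho_j$. Any limit is radial and convex, with $|\nabla Z|=1$, so $Z(\xi)=Z(0)+|\xi|$. Hence $z(x_j,t_j)/\rho_j\to1$, which is \eqref{radprof}. Letting $t\to T$ gives the final profile. By monotonicity in $|x|$, there is no other blow-up point.

By \eqref{cone} at $x=0$, the ratio $\uz(t)/(T-t)$ tends to some $c_*\in[0,\infty)$. Thus $(T-t)^\alpha M(t)\to(\alpha/c_*)^\alpha\in(0,\infty]$. If $u_t\ge0$, then $u_t>0$ by the strong maximum principle, since $u$ is not stationary. Corollary \ref{compact} ii) and Proposition \ref{comp} i) then give $u_0\in\cR$, so that $c_*>0$.
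\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th4}}]
The function $T(\lambda)=T(\lambda\varphi)$ is nonincreasing. It is thus differentiable at almost every point of the interval where it is finite. Fix such a point $\lambda$. For some $C_1>0$ and all small $\eps>0$,
\begin{equation}\label{lipT}
T(\lambda)-C_1\eps<T(\lambda+\eps)\le T(\lambda).
\end{equation}
Consider parameters $\lambda'\ge\lambda$ close to $\lambda$. By \eqref{zlow}, there is a small $\ell$, independent of $\lambda'$, such that $\zeta\ge-1/z$ on $\{z\le\ell\}$ and this set does not meet $\{t=0\}$.

The function $\partial_{\lambda'}u$ is a positive solution of $\cP\phi=0$. By Corollary \ref{compact} ii), it is bounded below on $\{z=\ell\}$. This bound is uniform in $\lambda'$: by \eqref{lipT}, the proof of the corollary only uses a lower bound on one fixed compact subset of $\Omega\times(0,T(\lambda))$. Proposition \ref{comp} ii) now gives $-\partial_{\lambda'}z\ge c>0$ on $\{z\le\ell\}$.

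Let $t$ be close to $T(\lambda)$, and put $\eps=(T(\lambda)-t)/C_1$, so that $t<T(\lambda+\eps)$. Integrating in $\lambda'$ at a minimum point $x$ of $z_\lambda(\cdot,t)$, we get
\[
0<z_{\lambda+\eps}(x,t)\le\uz_\lambda(t)-c\eps .
\]
Hence $\uz_\lambda(t)\ge c\,(T(\lambda)-t)/C_1$, which is the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Let $\varphi$ be smooth, radial and compactly supported in $\Omega$. Assume that it attains its maximum only on a sphere $|x|=r_0>0$, with $\varphi_{rr}<0$ there. For large $\lambda$, we have $\hat u_0=\lambda\varphi\in\cR$. By \eqref{up}, with $\delta$ small, $\hat u$ is bounded near the origin.

Let $u_0\to\hat u_0$. By Theorem \ref{th1} i) and its proof, $T\to\hat T$ and there is a fixed small $\ell$ such that $|\zeta|\le1/z$ on $\{z\le\ell\}$. By Lemma \ref{reg}, these sets are uniformly bounded, and the blow-up points stay away from $0$.

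The functions $\phi_{ij}=(x_i\partial_j-x_j\partial_i)z$ solve $\cL\phi=V\phi$, and they vanish identically for $\hat u$. They tend to $0$ uniformly on $\{z=\ell\}$. Indeed, up to any fixed time $t_0<\hat T$ this follows from continuous dependence, and on $[t_0,T)$ from the equicontinuity in Lemma \ref{reg}, since $T-t_0$ can be made arbitrarily small. By Proposition \ref{comp} ii), they tend to $0$ uniformly on $\{z\le\ell\}$.

The same bounds hold for $(x_{*i}\partial_{\xi_j}-x_{*j}\partial_{\xi_i})Z$ at each blow-up point $x_*$. So every vector $e$ occurring in $E$ is close to $\pm x_*/|x_*|$, for all $u_0$ in a small neighborhood of $\hat u_0$.
\end{proof}

\appendix
\section{Gradient estimate and parabolic regularity}

\begin{proof}[\textbf{Proof of Lemma \ref{grad}}]
Let $k=p/q$, $s=\Lambda+u$ and $g(u)=Ks^k$. Suppose that $|\nabla u|=g(u)$ for the first time at $(x_0,t_0)$, with $t_0>0$. If $\Omega=\R^N$, such a point exists whenever the estimate fails, because $\nabla u\to0$ at infinity. Let $e$ be the direction of $\nabla u(x_0,t_0)$. The function $J=\partial_eu-g(u)$ is nonpositive for $t\le t_0$ and vanishes at $(x_0,t_0)$.

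If $x_0\in\Omega$, then $\cP J\ge0$ at this point, that is, $\cP(g(u))\le0$. But $k(q-1)K^q=p+1$, so \eqref{Pg} gives
\[
\cP(g(u))\ge\frac gs\Big((p+1)s^p-k^2K^2s^{2k-1}-ps^p\Big)>0
\]
for large $\Lambda_0$, since $2k-1<p$.

If $x_0\in\partial\Omega$, then $e$ is the inner normal, so $\partial_eJ\le0$. The equation on the boundary gives $\partial_e^2u\ge g(0)^q-C(\Omega)g(0)$. Hence
\[
\partial_eJ\ge g(0)\big(K^{q-1}\Lambda^{p-k}-C(\Omega)-kK\Lambda^{k-1}\big)>0
\]
for large $\Lambda_0$, since $p-k>k-1>0$. Both cases are impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{reg}}]
Extend $u$ by $0$ outside $\Omega$. By Lemma \ref{grad}, $(\Lambda+u)^{-1/\alpha}$ is Lipschitz in $x$ with constant $K/\alpha$. So there is $c_1>0$ such that $|u(x_0,t)-L|\le L/4$ implies $L/2\le u(\cdot,t)\le2L$ on the ball $B(x_0,c_1L^{-1/\alpha})$. This ball is then contained in $\Omega$, and on it
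\[
|\nabla u|\le CL^{p/q},\qquad|u_t-\Delta u|\le CL^p .
\]
We test the equation against a mollifier of radius $\eps L^{-1/\alpha}$, with $\eps\le c_1$. As long as $|u(x_0,\cdot)-L|\le L/4$ between $t_0$ and $t$, we get
\[
|u(x_0,t)-L|\le C\eps L+C\eps^{-1}L^p|t-t_0| .
\]
Taking $\eps$ small, a continuity argument proves the first assertion with $r_L=cL^{1-p}$.

On this cylinder, the interior $L^r$ estimates for the heat equation give a H\"older bound for $\nabla u$, and hence for $u_t-\Delta u$. Schauder estimates, applied to $u$ and then to its difference quotients, give the second assertion. If $\|u_0\|_{C^3}\le C_0L$, the estimates for $u$ hold up to $t=0$. The size of the cylinder and all the data of these linear estimates are controlled by powers of $L$, which gives the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{compact}}]
By Lemma \ref{grad}, $M$ is unbounded, and comparison with the ODE shows that $M(t)\to\infty$. Let $r=\min(r_L,T/2)$. If $u(x,t)\ge L$ for some $t\ge T-r$, then $u(x,T-r)\ge L/2$ by Lemma \ref{reg}. Since $u\in C([0,T-r];X)$, this proves i).

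For ii), by compactness we need only consider points $(x_0,t_0)$ of the level set with $t_0\ge T-r$. On $B(x_0,r/2)\times[T-r,t_0]$ the drift in $\cP$ is bounded, uniformly in $(x_0,t_0)$. Moreover, $\phi(\cdot,T-r)\ge c>0$ on all these balls, by i). Comparison with the subsolution $c'e^{-Ct}(r^2/4-|x-x_0|^2)^2$, with $c'$ small and $C$ large, concludes the proof.
\end{proof}

\end{document}
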